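# Positive ternary quadratic forms with the same values: the conjectures of Kaplansky and Hsia up to finitely many exceptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, apart from the two families identified by Kaplansky, there are up to scaling only finitely many pairs of inequivalent positive definite real ternary quadratic forms with the same set of values. For forms that are not proportional to rational forms there are no exceptions. Hsia's conjecture on forms in one genus also follows, up to finitely many exceptions. Moreover, two forms have the same values as soon as their values agree up to an absolute constant times the third successive minimum.

## 1. Introduction

For a real quadratic form $Q$ in $n$ variables, put $V(Q)=Q(\mathbb Z^n)$. Equivalence means $\mathrm{GL}_n(\mathbb Z)$-equivalence.

Bringmann and Kane [BK] express the representation numbers of many ternary forms through Hurwitz class numbers $H$. Different forms often share one formula. For example, $x^2+y^2+z^2$ and $x^2+2y^2+2z^2$ both have representation numbers $c(n)(H(4n)-2H(n))$ with $c$ periodic [BK, Lemma 4.1], and they represent the same integers. Are such coincidences sporadic? An identity $r_Q(n)=d(n)r_{Q'}(n)$ with an arbitrary positive factor $d(n)$ says exactly that $V(Q)=V(Q')$. So the general question is how far a ternary form is determined by the numbers it represents.

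Call a pair of positive definite ternary forms **standard** if the forms are equivalent to each other, or if for some $c,d>0$ they are equivalent, in some order, to

$$c(x^2-xy+y^2)+dz^2,\qquad c(x^2+3y^2)+dz^2, \tag{1}$$

or to

$$c(x^2-xy+y^2)+d(x+y+3z)^2,\qquad c(x^2+3y^2)+d(x+3z)^2. \tag{2}$$

The forms of a standard pair have the same values. Indeed, with $\omega=e^{2\pi i/3}$, multiplication by a power of $\omega$ moves any element of $\mathbb Z[\omega]$ into $\mathbb Z[\sqrt{-3}]$, and it preserves the residue modulo $\sqrt{-3}$.

### Previous work

Delone and Watson settled the binary problem [Wa]. Schiemann [Sc] proved, with a computer, that a positive ternary form is determined by its values *counted with multiplicity*. Without multiplicities there are two conjectures.

- **Hsia (1981)** [Hs]: positive ternary forms in the same genus that primitively represent the same integers are equivalent.
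- **Kaplansky (1997)**, see [OT, Ju]: if $V(Q)=V(Q')$, then the pair is standard or both forms are multiples of regular forms.

Do proved Kaplansky's conjecture for diagonal forms (see [OT]). Jagy and Oishi-Tomiyasu found likely counterexamples by computer, including two to Hsia's conjecture. Ju [Ju] proved that four pairs do violate Kaplansky's conjecture, so some exceptions must be allowed.

Oishi-Tomiyasu [OT] conjectured that all nonstandard pairs come from a list of 53 sets of forms. She reduced the case of irrational forms to a statement about pencils of rational forms. She proved that statement when the determinant of the pencil has a repeated factor, and in general she obtained equivalence over $\mathbb Q$ up to a scalar. To my knowledge, both the finiteness of the exceptions and the irrational case have remained open.

### Results

Let $a_3(Q)$ be the least $t$ such that $Q\le t$ on three independent integer vectors.

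**Theorem.** There are an absolute constant $C$ and a finite set $\mathcal E$ of pairs $(E,E')$ of integral ternary forms with $V(E)=V(E')$ such that the following holds. Let $Q,Q'$ be positive definite real ternary forms with

$$V(Q)\cap[0,X]=V(Q')\cap[0,X],\qquad X=C\min\bigl(a_3(Q),a_3(Q')\bigr).$$

Then either $(Q,Q')$ is standard, or $Q,Q'$ are equivalent to $cE,cE'$ for some $c>0$ and $(E,E')\in\mathcal E$. In particular $V(Q)=V(Q')$.

**Corollary.**

1. Kaplansky's conjecture holds with finitely many exceptions, up to scaling and equivalence. It holds without exception for forms that are not proportional to rational forms.
2. Hsia's conjecture holds with finitely many exceptions, up to scaling and equivalence. This remains true with "same genus" weakened to "same determinant" and with "primitively" deleted.
3. Apart from finitely many similarity classes, a flat three-dimensional torus is determined among flat tori by its volume and its set of Laplace eigenvalues, without multiplicities.

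Part 1 is immediate. For parts 2 and 3, note that the determinants in (1) and in (2) have ratio $4$. The primitive values determine all values, and the eigenvalues of a torus are $4\pi^2$ times the squared lengths in the dual lattice.

The proof is unconditional and uses no computation. It is a compactness argument, so it does not give the value of $C$ or show that $\mathcal E$ is Oishi-Tomiyasu's list.

### Quoted results

Besides one case of Proposition A below, we use the following.

- **(DW)** [Wa] Two inequivalent positive definite real binary forms with the same values are equivalent to $c(s^2+st+t^2)$ and $c(s^2+3t^2)$ for some $c>0$.
- **(J)** [Ja] A strictly convex plane arc of length $R\ge1$ contains $O(R^{2/3})$ integer points.
- **(HB)** [HB, Theorem 5] An irreducible curve of degree $e$ in $\mathbb P^3$ has $O_{e,\varepsilon}(R^{2/e+\varepsilon})$ rational points of height at most $R$.
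- **(P)** [Pi] An irreducible surface of degree $e$ in $\mathbb A^4$ has $O_{e,\varepsilon}(R^{1+1/e+\varepsilon})$ integer points of size at most $R$.
- **(H)** Hilbert irreducibility [Se, §§3.2, 3.4]. If $F$ is a number field and $f\in F[x_1,x_2,x_3]$ is not a square, then the $x\in\mathbb Z^3$ for which $f(x)$ is a square in $F$ have density zero.
- **(L)** Linnik's theorem for ray classes [We], [TZ, §3]. There is an absolute constant $A$ with the following property. Let $K$ be a number field of degree at most $2$, let $\mathfrak q$ be a nonzero ideal, and put $D=2|d_K|\,\mathrm N\mathfrak q$. For $x\ge D^A$, every narrow ray class modulo $\mathfrak q$ contains at least $D^{-A}x/\log x$ degree-one primes of norm at most $x$.

## 2. Reduction to two propositions

### Conventions

"Reduced" means Minkowski reduced. The reduced forms $Q=\sum a_ix_i^2+\sum_{i<j}b_{ij}x_ix_j$ are defined by $a_1>0$ and finitely many homogeneous integral linear inequalities, including $|b_{ij}|\le a_i$ and $b_{12}\ge0$. The numbers $a_1\le a_2\le a_3$ are the successive minima, and $Q(x)\asymp\sum a_ix_i^2$ with absolute constants.

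Except in §3, our objects depend on a suppressed index $\nu\in\mathbb N$. Choose a nonprincipal ultrafilter on $\mathbb N$. Each assertion is meant for a set of $\nu$ in the ultrafilter, and limits are taken along it. **Fixed** means independent of $\nu$, and implied constants are fixed. Thus every nonnegative quantity is either bounded or tends to infinity, and every bounded integer is fixed.

**Lemma 1.** Every $\theta\in\mathbb R^n$ lies in a fixed rational subspace $W$ such that every fixed rational linear form vanishing at $\theta$ vanishes on $W$.

*Proof.* These linear forms make up a finite-dimensional $\mathbb Q$-vector space. Let $W$ be the zero set of a basis. ∎

**Proposition A (pencils).** Let $q=(A,B)$ and $q'=(A',B')$ each be a linearly independent pair of rational ternary forms, with $A,A'$ positive definite. If $q(\mathbb Z^3)=q'(\mathbb Z^3)$ in $\mathbb Q^2$, then $(A,A')$ is standard.

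**Proposition B (bounded matching).** Let $Q,Q'$ be reduced forms whose values agree up to $X$, where $X/\min(a_3,a_3')\to\infty$. Then every fixed $x\in\mathbb Z^3$ has a **fixed match**, that is, a fixed $y\in\mathbb Z^3$ with $Q(x)=Q'(y)$.

Proposition B is obvious when all the successive minima are comparable. The difficulty is that in a degenerating lattice, a vector with small coordinates can have the same length as a vector with huge coordinates.

### Proof of the Theorem

Enumerate, up to scaling and equivalence, the pairs of positive integral ternary forms with equal value sets. If the Theorem is false, then for each $\nu$ there is a reduced nonstandard pair $(Q,Q')$, not among the first $\nu$ pairs, whose values agree up to $\nu\min(a_3,a_3')$.

Apply Lemma 1 to the coefficients of $(Q,Q')$. By Proposition B, for every $x$ there is $y$ such that $A(x)=A'(y)$ for all $(A,A')\in W$. The same holds with the two forms exchanged. In particular, both projections from $W$ to the space of forms are injective.

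If $\dim W=1$, then $(Q,Q')$ is proportional to a fixed integral pair with equal value sets, contrary to our choice.

Suppose $\dim W\ge2$. Given a rational positive definite $(A,A')\in W$, choose an independent rational $(B,B')\in W$. Proposition A shows that $(A,A')$ is standard. Hence $(Q,Q')$ is a limit of standard pairs.

But standard pairs form a closed subset of the positive definite pairs. Indeed, along a convergent sequence, the lower bound for the minimum and the upper bound for the determinant keep $c,d$ in (1) and (2) in a compact subset of $(0,\infty)$. The matrices giving the equivalences are then bounded. So $(Q,Q')$ is standard, a contradiction. ∎

## 3. Proof of Proposition A

If $\det(sA+tB)$ or $\det(sA'+tB')$ has a repeated factor, the result is [OT, Proposition 1.2 of the arXiv version]. There it is shown that the pencils are then equivalent or, after a common change of pencil basis, equivalent to those in (1) or (2).

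Assume that neither has a repeated factor. We prove that $q$ and $q'$ are equivalent. The plan is to count points off the lines of a surface and then study coverings by sublattices. A similar plan is used for binary forms of higher degree in [HB, FK].

Choose real coordinates, defined over a number field $F$, in which

$$A=\sum x_i^2,\quad B=\sum\mu_ix_i^2,\qquad A'=\sum y_i^2,\quad B'=\sum\mu_i'y_i^2.$$

The two copies of $\mathbb Z^3$ become lattices $L,L'\subset F^3$.

A primitive $\xi\in\bigwedge^2L$ corresponds to a plane $\Pi\subset\mathbb QL$, with $\xi=e\wedge f$ for a basis $e,f$ of $L\cap\Pi$. Write $\xi_i$ for the coordinates of $e\times f$. The determinant of $sA+tB$ on this basis is

$$\delta_\xi=\sum_i\xi_i^2p_i,\qquad p_i=\prod_{j\ne i}(s+\mu_jt).$$

The $p_i$ form a basis of the binary quadratic forms. So for $\xi$ outside a proper Zariski closed set, $\delta_\xi\det(sA'+tB')$ has five distinct roots. For such $\xi$,

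$$S=\{q(x)=q'(y)\}\subset\mathbb P(\Pi\oplus\mathbb QL')$$

is a smooth quartic del Pezzo surface. It contains sixteen lines, and its conics form ten pencils.

**Step 1.** *For such $\xi$ and every $x\in L\cap\Pi$, there is a linear map $g:\Pi\to\mathbb QL'$ with $q'\circ g=q|_\Pi$ and $gx\in L'$.*

By Siegel's lemma, each rational point of $S$ of height at most $R$ lies on a hyperplane of height $O(R^{1/4})$. There are $O(R^{5/4})$ such hyperplanes. The hyperplanes containing a conic of $S$ lie in a projective variety of dimension at most two, so only $O(R^{3/4})$ of ours contain a conic. By (HB), the number of points of height at most $R$ off the lines is

$$O\bigl(R^{5/4+2/3+\varepsilon}+R^{3/4+1+\varepsilon}\bigr)=o(R^2).$$

A line not defined over $\mathbb Q$ has at most one rational point. Since $A'$ is definite, a rational line is the graph of a linear map $g$ with $q'\circ g=q|_\Pi$.

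Every primitive $x\in L\cap\Pi$ of size at most $R$ gives a point $(x,y)\in S$ of height $O(R)$ with $y\in L'$. Hence the finitely many finite-index subgroups $\{x\in L\cap\Pi:gx\in L'\}$ contain all primitive vectors outside a set of density zero. The primitive vectors congruent to a given one, to a given modulus, have positive density. So these subgroups contain every primitive vector, and therefore every vector.

**Step 2: the maps $g$ are sign changes.** Given $g$, put $\xi'=ge\times gf\in F^3$. Then $\sum\xi_i'^2p_i'=\delta_\xi$. Writing $p_j=\sum_ic_{ij}p_i'$, we obtain

$$\xi_i'^2=\sum_jc_{ij}\xi_j^2.$$

By (H), each form on the right is the square of a linear form. So the invertible matrix $(c_{ij})$ has one nonzero entry in each row. The $p_i$ and $p_i'$ are monic in $s$. Thus, after renumbering, $p_i=p_i'$ and $\mu_i=\mu_i'$.

Now $q=q'$ as maps on $\mathbb R^3$, and $\xi_i'=\pm\xi_i$. Let $D=\{\pm1\}^3$ act diagonally. For some $d\in D$, the map $dg$ preserves the real span of $\Pi$. It also preserves the pencil on that plane, whose two eigenvalues are distinct. So either $dg=\pm1$, or $dg$ has opposite signs on the two eigenlines.

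In the second case the eigenlines are defined over $F$, and $\operatorname{disc}\delta_\xi$ is a square in $F$. This discriminant is $\Psi(\xi_1^2,\xi_2^2,\xi_3^2)$ for a nondegenerate quadratic form $\Psi$. It has a smooth complex zero with $\xi_1\xi_2\xi_3\ne0$, so it is not a square polynomial. By (H), for all $\xi$ outside a set of density zero, every $g$ is the restriction of an element of $D$.

Let $D_0$ be the set of $d\in D$ for which $L\cap dL'$ has rank three. Discard also the finitely many planes spanned by the other groups $L\cap dL'$. For the remaining planes,

$$L\cap\Pi\subset D_0L'.$$

Choose $m\ge1$ with $mL\subset dL'$ for all $d\in D_0$. Given $x\in L$, take a primitive $\xi_0$ with $\xi_0\wedge x=0$, and then a remaining $\xi\equiv\xi_0\pmod m$. Its plane meets $x+mL$. Hence $L\subset D_0L'$, and by symmetry $L'\subset D_0L$.

**Step 3: $L'=dL$ for some $d\in D$.** After replacing $L'$ by a sign change, $D_0$ is a group containing $-1$. If $|D_0|\le4$, then $L$ is a union of at most two subgroups $L\cap dL'$, so it lies in one $dL'$. By symmetry and comparison of covolumes, equality holds.

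Suppose $D_0=D$. Then $DL=DL'$, and the coordinate axes are rational for both lattices. Let $M,M'$ be their intersections with the plane $x_3=0$. On this plane put $\sigma=\operatorname{diag}(1,-1)$.

The lattice $M$ has a basis $(a,0),(b,c)$ with $a,c>0$. The set $M\cup\sigma M$ determines $a$, $c$ and $\pm b\bmod a$. So we may assume $M'=M$.

The least positive third coordinates in $L$ and $L'$ agree. Let $M+v$ and $M+v'$ be the slices at that height. Their unions under $\{\pm1,\pm\sigma\}$ coincide. We are done if $v'\equiv\pm v\pmod M$ or if $\sigma M=M$. Otherwise

$$M+v'\subset\sigma(M+v)\cup\sigma(M-v),$$

and the same holds with $v,v'$ exchanged.

Put $M_0=M\cap\sigma M$ and $M_1=M+\sigma M$. Each set on the right meets $M+v'$ in at most one coset of $M_0$. So $[M:M_0]=2$, the two sets are distinct, and both meet $M+v'$. It follows that $M_0=2M_1$ and

$$2v\notin M,\qquad v'\equiv\sigma v\equiv-\sigma v\pmod{M_1}.$$

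By symmetry $2v'\notin M$, which gives $2v\notin\sigma M$. Thus $2v\in M_1\setminus(M\cup\sigma M)$, and so $2v\equiv e+\sigma e\pmod{2M_1}$ for $e\in M\setminus M_0$. Therefore $\sigma v\equiv v\pmod{M_1}$, and

$$v'\in v+M_1=(v+M)\cup(-v+M),$$

a contradiction. ∎

## 4. Equal lengths in two planar cosets

**Proposition C.** Let $M\subset\mathbb R^2$ be a lattice of covolume one whose squared length is proportional to a primitive integral form of discriminant $-\Delta$. Let $v,v'\in\mathbb QM$, let $m$ be the order of $v$ modulo $M$, and put $N=\max(\Delta,m)$. Suppose that $M$ has a basis of vectors of length $o(Z)$, and that $N/(\log Z)^3\to\infty$. Then there are at most four linear isometries $g$ such that all but $o(Z^2)$ solutions of

$$x\in M+v,\qquad y\in M+v',\qquad |x|=|y|\le Z$$

satisfy $y=gx$ for one of them.

*Proof.* **Step 1: the isometries.** Let $n(g)$ be the least positive integer $n$ with $ngM\subset M$, or $\infty$ if there is none. Taking adjugates shows that $n(g^{-1})=n(g)$. Let $\mathcal G$ consist of the isometries with $n(g)\le N^{1/5}$ whose graph contains a solution.

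Suppose $g_1\ne\pm g_2$ in $\mathcal G$ have the same determinant, and put $n=n(g_1)n(g_2)$. Then $ng_1^{-1}g_2$ is a nonreal complex multiplication of $M$ of absolute value $n$. So $\Delta\le4n^2$.

Also $g_iv-v'\in n(g_i)^{-1}M$. Thus $n(g_1-g_2)$ is an endomorphism of $M$ sending $v$ into $M$. Its determinant is nonzero and at most $4n^2$ in absolute value, so $m\le4n^2$. This gives $N\le4N^{4/5}$, which is false. Hence $|\mathcal G|\le4$.

From now on consider only solutions off the graphs of $\mathcal G$. Put

$$w=y+x\in M+v^+,\qquad u=y-x\in M+v^-,\qquad v^\pm=v'\pm v.$$

These vectors are nonzero, perpendicular, and of length at most $2Z$. Let $e,f$ be primitive vectors of $M$ on $\mathbb Rw$ and $\mathbb Ru$ respectively. The reflection $\sigma$ fixing $e$ sends $x$ to $y$, and $n(\sigma)\le[M:\mathbb Ze+\mathbb Zf]=|e||f|$. Therefore $|e||f|>N^{1/5}$.

**Step 2: solutions with $|e|,|f|\le4Z$.** Each pair $(e,f)$ gives $O(Z^2/(|e||f|))$ solutions.

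Work in a basis of $M$. Let $G$ be the Hessian matrix of the primitive form. It has determinant $\Delta$, and its entries have greatest common divisor $1$ or $2$. Put $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Since $f^{\mathsf T}Ge=0$ and $GJG=\Delta J$, we have

$$Ge=\pm\delta Jf,\qquad Gf=\pm(\Delta/\delta)Je$$

for a positive divisor $\delta$ of $\Delta$.

Take two pairs that occur, with the same $\delta$ and with $e_1\ne\pm e_2$. Put $d=\det(e_1,e_2)$ and $d'=\det(f_1,f_2)$. Multiplying $G(e_1\ e_2)\equiv0\pmod\delta$ by the adjugate of $(e_1\ e_2)$ gives $\delta\mid2d$. Similarly $(\Delta/\delta)\mid2d'$.

Each line $\mathbb Re_i$ meets $M+v^+$. So $\det(e_i,v^+)\in\mathbb Z$, and hence $dv^+\in M$. Similarly $d'v^-\in M$, and so $m\mid2dd'$. If $\vartheta$ is the angle between $e_1$ and $e_2$, we conclude that

$$|e_1||f_1||e_2||f_2|\sin^2\vartheta=|dd'|\ge N/4.$$

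For each $\delta$, there are therefore $O(1+Y/\sqrt N)$ pairs with $Y<|e||f|\le2Y$. Sum over $\delta\mid\Delta$ and over dyadic $Y$ between $N^{1/5}$ and $16Z^2$. The number of solutions is at most

$$Z^2N^{o(1)}\bigl(N^{-1/5}+N^{-1/2}\log Z\bigr)=o(Z^2).$$

**Step 3: the remaining solutions.** Replacing $x,v$ by $-x,-v$ exchanges $u$ and $w$, so it suffices to treat $|f|>4Z$. Then $w$ determines $u$, and we need only count the $w$ that occur. Implied constants in this step are absolute.

Fix a large $R$ and put $\eta=R^{-1/10}$. Divide the disc of radius $2Z$ into $\lceil Z^2/R^2\rceil$ equal sectors. For a sector $S$, let $\phi_S$ multiply the direction of its bisector by $R/Z$ and the perpendicular direction by $Z/R$. This map preserves area and sends $S$ into a disc of radius $O(R)$.

Let $S^\perp$ be $S$ rotated through a right angle. Call $S$ *good* if neither $\phi_SM$ nor $\phi_{S^\perp}M$ has a nonzero vector shorter than $\eta$.

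Put $\rho=\eta Z/R$. A primitive $z\in M$ can make a sector bad only if $|z|\le2\rho$, and it then does so for $O(\rho/|z|)$ sectors. There are $O(1+t^2)$ primitive vectors of length at most $t$. The reciprocal of the shortest length is $o(Z)$. Hence there are $O(\rho^2)$ bad sectors.

Each good sector contains $\operatorname{area}(S)+O(R/\eta)$ points of $M+v^+$, and the whole disc contains $4\pi Z^2+o(Z^2)$. Subtracting, we find that the bad sectors contain $O(R^{-1/5}Z^2)$ points.

Now let $w$ lie in a good sector $S$, so that $u\in\pm S^\perp$. Reduced bases of the two transformed lattices give affine coordinates $p,q\in\mathbb Z^2$ for $w,u$, of size $O(R^{11/10})$. Perpendicularity becomes

$$\Phi(p,q)=(p+\alpha^+)^{\mathsf T}G^*(q+\alpha^-)=0.$$

Here $G^*\in\mathrm{GL}_2(\mathbb Z)\,G\,\mathrm{GL}_2(\mathbb Z)$, and the order of $\alpha^\pm$ modulo $\mathbb Z^2$ is the order of $v^\pm$ modulo $M$.

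We use a device from [HB, Theorem 4]. Suppose that every polynomial of degree at most two vanishing on the solutions in this sector is a multiple of $\Phi$. By Cramer's rule, $\Phi$ is then proportional to an integer polynomial with coefficients $R^{O(1)}$. This bounds $G^*$ and the denominators of $\alpha^\pm$. So $N\le R^{O(1)}$, contrary to $N\to\infty$.

Since $\Phi$ is irreducible, the solutions therefore lie on a surface of degree at most four. By (P), the components other than planes contribute $O(R^{17/10})$ points.

Suppose a plane component contains three of our solutions with noncollinear $w$. A real plane in the cone $|x|=|y|$ is the graph of a linear isometry $g$. As $w=(1+g)x$, this $g$ is a rotation. The identity $|1+g|^2+|1-g|^2=4$ gives

$$4|\det(x_2-x_1,x_3-x_1)|=|\det(w_2-w_1,w_3-w_1)|+|\det(u_2-u_1,u_3-u_1)|=O(R^2).$$

Thus $g$ maps a sublattice of $M$ of index $O(R^2)$ into $M$. Then $g\in\mathcal G$, a contradiction. So each plane contributes only collinear $w$, at most $O(R^{11/10})$ of them.

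The good sectors contribute $O(R^{-3/10}Z^2)$ in total. Since $R$ was arbitrary, the proposition follows. ∎

## 5. Covering the values of a binary quadratic polynomial

**Lemma 2.** Suppose that boundedly many cosets of subgroups of $\mathbb Z^n$ cover a proportion $1-o(1)$ of a box whose sides all tend to infinity. Then they cover $\mathbb Z^n$.

*Proof.* If a subgroup has unbounded or infinite index, then some coordinate vector has unbounded or infinite order in the quotient. Its cosets each cover a proportion $o(1)$ of the box. The other cosets are fixed. The complement of their union is periodic and has density zero, so it is empty. ∎

**Proposition D.** Let $T\to\infty$. Let $B=s^2+bst+ct^2$ with $|b|\le1\le c$, and suppose $U\asymp T/\sqrt c$ and $U\ge T^{1/4}$. For fixed $r$ and $0\le j\le r$, let

$$P_j(x)=B(x+v_j)+h_j,$$

with $v_j$ bounded and $h_j=O(T^2)$. Assume that $b,c,v_j,h_j$ are rational of height $T^{O(1)}$. Suppose that $P_0(x)\in\bigcup_{j\ge1}P_j(\mathbb Z^2)$ for every $x$ in

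$$\mathcal B=\{(s,t)\in\mathbb Z^2:|s|\le T,\ |t|\le U\}.$$

Then for every fixed $x\in\mathbb Z^2$ with $x\ne-v_0$, there is $j\ge1$ with $h_j=h_0$ and $P_0(x)\in P_j(\mathbb Z^2)$.

*Proof.* Let $B_0=a_0s^2+b_0st+c_0t^2$ be the primitive positive integral multiple of $B$, of discriminant $-\Delta$. Let $m_j$ be the order of $v_j$ modulo $\mathbb Z^2$. Call a quantity *small* if it is at most $(\log T)^{O(1)}$.

**Case 1: $\Delta m_0$ is not small.** After rescaling, Proposition C applies to $v_0$ and each $v_j$, with $Z\asymp\sqrt{TU}$. The basis vectors have length $O(Z/U)$. Taking $j=0$ gives

$$\#\{(x,x')\in\mathcal B^2:P_0(x)=P_0(x')\}=O(TU). \tag{3}$$

Suppose $h_j\ne h_0$. We show by Turán's variance method that only $o(TU)$ points $x\in\mathcal B$ have $P_0(x)=P_j(y)$ for some $y$. Any such $y$ lies in a fixed dilate $\mathcal B'$ of the box.

Consider the odd primes $p\le U^{1/10}$ at which all the data are integral and both $\operatorname{disc}B$ and $h_0-h_j$ are units. Only $O(\log T)$ primes have been excluded, so the reciprocals of the remaining primes have sum $(1+o(1))\log\log T$. Choose a sign $\chi$ such that the set $\mathcal P$ of those with $\left(\frac{\operatorname{disc}B}{p}\right)=\chi$ satisfies

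$$\Lambda=\sum_{p\in\mathcal P}\frac1p\to\infty.$$

Let $\omega(n)$ count the $p\in\mathcal P$ with $n\equiv h_0\pmod p$.

Modulo $p$, the congruence $P_0(x)\equiv h_0$ has $p+\chi(p-1)$ solutions, whereas $P_j(y)\equiv h_0$ has $p-\chi$. Each residue class modulo $n\le U^{1/5}$ occupies a proportion $n^{-2}(1+O(n/U))$ of either box. Hence $\omega(P_0(x))$ has mean $(1+\chi)\Lambda+O(1)$ on $\mathcal B$, and $\omega(P_j(y))$ has mean $\Lambda+O(1)$ on $\mathcal B'$. Both variances are $O(\Lambda)$.

By Chebyshev's inequality, apart from $o(TU)$ points of each box,

$$|\omega(P_0(x))-(1+\chi)\Lambda|<\Lambda/2,\qquad |\omega(P_j(y))-\Lambda|<\Lambda/2.$$

These conditions are incompatible with $P_0(x)=P_j(y)$. So there are only $o(TU)$ common values. By (3) and Cauchy–Schwarz, they are taken at $o(TU)$ points of $\mathcal B$.

Thus all but $o(TU)$ points of $\mathcal B$ are accounted for by the indices with $h_j=h_0$. By Proposition C, all but $o(TU)$ points then lie in boundedly many sets

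$$\{x\in\mathbb Z^2:g(x+v_0)\in\mathbb Z^2+v_j\},$$

where $j\ge1$, $h_j=h_0$, and $g$ is an isometry of $B$. Each nonempty set of this kind is a coset of a subgroup. By Lemma 2 they cover $\mathbb Z^2$, as required.

**Case 2: $\Delta m_0$ is small.** Then $c$ is small too. Divide the indices $j\ge1$ into three sets:

- $J_1$, where $h_j\ne h_0$;
- $J_2$, where $h_j=h_0$ and $m_j$ is not small;
- $J_3$, where $h_j=h_0$ and $m_j$ is small.

Let $K=\mathbb Q(\sqrt{-\Delta})$, with ring of integers $\mathcal O$, and put $m=m_0\prod_{j\in J_3}m_j$. Identify $\mathbb Q^2$ with $K$ by

$$(s,t)\mapsto m\bigl(2a_0s+(b_0+\sqrt{-\Delta})t\bigr).$$

Then $B=\kappa\mathrm N$, where $\mathrm N$ is the norm and $\kappa=(2a_0m)^{-2}$. The lattice $\mathbb Z^2$ becomes a lattice $M$ with $f\mathcal O\subset M\subset\mathcal O$ for a small integer $f$. Also $v_j\in\mathcal O$ for $j=0$ and for $j\in J_3$.

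Put $w=x+v_0$. It is a nonzero element of $\mathcal O$ of small norm. We shall multiply it by a prime element chosen to avoid $J_1$ and $J_2$.

For $j\in J_1$ put $\lambda_j=(h_j-h_0)/\kappa$. Choose distinct small inert primes $p_j\nmid f\,\mathrm Nw$ such that $\lambda_j$ is a $p_j$-adic unit. This is possible by (L), because primes congruent to $-1$ modulo $\Delta$ are inert and only $O(\log T)$ primes must be avoided.

The norm is surjective on units modulo $p_j^2$. So there is an invertible residue class modulo $f\prod p_j^2$ whose elements $\pi$ satisfy

$$\pi\equiv1\pmod f,\qquad \mathrm N(\pi w)\equiv\lambda_j+p_j\pmod{p_j^2}\quad(j\in J_1).$$

The modulus is small. By (L), at least $T/(\log T)^{O(1)}$ rational primes up to $T$ are norms of such elements $\pi$.

For each of these, $\pi w\in M+v_0$ has coordinates at most $T^{1/2}(\log T)^{O(1)}$, so it comes from a point of $\mathcal B$. The value $B(\pi w)+h_0$ is therefore taken by some $P_j$ with $j\ge1$.

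We cannot have $j\in J_1$. Indeed, $\mathrm N(\pi w)-\lambda_j$ has valuation one at an inert prime, so it is not a norm from $K$.

Suppose $j\in J_2$ and the value is $P_j(y)$. Then $B_0(y+v_j)\in m_0^{-2}\mathbb Z$. If $G$ is the Hessian matrix of $B_0$, this determines $m_0^2y^{\mathsf T}Gv_j$ modulo $1$. So $y$ lies in a single coset of index $I\ge m_j/(m_0^2\Delta)$, and $I$ is not small. Such a coset has $O(R^2/I+R)$ points in a square of side $R$. Taking $R=T^{1/2}(\log T)^{O(1)}$, we see that $J_2$ accounts for a vanishing proportion of our values.

Hence, for some $\pi$ and some $j\in J_3$, there is $w''\in M+v_j\subset\mathcal O$ with $\mathrm Nw''=\mathrm N\pi\,\mathrm Nw$. Either $\pi$ or $\bar\pi$ divides $w''$. Both are congruent to $1$ modulo $f$, so the quotient lies in $M+v_j$. Its norm is $\mathrm Nw$, as required. ∎

## 6. Proof of Proposition B

A **row** is a set $\{(s+\beta)^2+c:s\in\mathbb Z\}$, with real parameters $(\beta,c)$.

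**Lemma 3.** Let $R\ge1$, and consider the numbers $(s+\beta)^2+c$ with $s\in\mathbb Z$ and $|s+\beta|\le R$.

1. A row with parameters $(\beta',c')$, where $c'\ne c$, contains these numbers for only $O(R^{2/3})$ values of $s$.
2. If $r$ rows together contain them for all but at most one $s$, and $R\ge C_0r^3$, then one of these rows has $c'=c$ and $\beta'\equiv\pm\beta\pmod1$.

The constants are absolute.

*Proof.* In part 1, the solutions $(s,s')$ lie on a nondegenerate hyperbola. Since $(s'+\beta')^2$ lies in an interval of length $R^2$, the integer $s'$ lies in two intervals of length at most $R$. Apply (J). Part 2 follows from part 1. ∎

Now let $Q,Q'$ be as in Proposition B. Their minima agree, so scale them to have $a_1=a_1'=1$. Put $T^2=\min(a_3,a_3')$.

**Step 1: if $T\to\infty$, we may assume that all coefficients are rational of height $T^{O(1)}$.** This is a sign-preserving rounding in the spirit of [FT].

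Decrease $X$ to an integer at most $T^3$, keeping $X/T^2\to\infty$. Let $\theta\in\mathbb R^{12}$ list the coefficients. For each integer vector $n$ with entries at most $T^4$ in absolute value, require $n\cdot\theta^*$ to be $\ge1$, $=0$ or $\le-1$, according to the sign of $n\cdot\theta$.

A large multiple of $\theta$ satisfies these conditions. The polyhedron they define contains no line, so it has a vertex $\theta^*$. By Cramer's rule, this vertex is rational of height $T^{O(1)}$.

Replace $\theta$ by $\theta^*$ and rescale so that $a_1=1$. The new forms are reduced, and $T^2$ has changed by at most one. Their values still agree up to $X$, because this involves only vectors of size $O(X^{1/2})$. The fixed matches are unchanged.

**Notation.** Completing squares, write

$$Q(s,t,k)=(s+\beta(t,k))^2+\overline Q(t,k),\qquad \overline Q(t,k)=b(t+\gamma k)^2+hk^2.$$

Here $b\asymp a_2$ and $h\asymp a_3$, while $\gamma$ and the coefficients of the linear form $\beta$ are bounded. With $B(s,t)=Q(s,t,0)$ we also have

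$$Q(s,t,k)=B((s,t)+kv)+hk^2$$

for a bounded $v$. Use primes for the corresponding data of $Q'$.

Each $z=(t,k)$ indexes a row of values of $Q$. Say that $z$ and $z'$ **correspond** if

$$\overline Q(z)=\overline Q{}'(z'),\qquad \beta(z)\equiv\pm\beta'(z')\pmod1.$$

If fixed $z,z'$ correspond, then every fixed $(s,z)$ has a fixed match $(s',z')$.

**Step 2: $a_2\asymp a_2'$.** Suppose $a_2'/a_2\to\infty$. For every fixed $s$, the value $Q(s,1,0)=O(a_2)$ is less than both $X$ and $a_2'$. So it is the square of an integer. Since $b\ne0$, this contradicts Lemma 3. The other direction is symmetric.

Put $U=T/\sqrt{\min(a_2,a_2')}$. Values of either form of size $O(T^2)$ come from vectors $(O(T),O(U),O(1))$.

**Step 3: if $U\to\infty$, then $B=B'$ or $\{B,B'\}=\{s^2+st+t^2,\ s^2+3t^2\}$.**

We first show that every fixed $(s,t,0)$ has a fixed match. This is clear if $a_2$ is bounded. If $a_2\to\infty$, fix $t$. For every fixed $s$ we have $Q(s,t,0)\le(t^2+1)a_2$. These values lie in rows of $Q'$ indexed by a fixed finite set. Lemma 3, with a large fixed $R$, gives a corresponding row.

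The matches have third coordinate zero, because $a_2=o(a_3')$. By symmetry and Lemma 1, $V(B)=V(B')$. Now apply (DW) and the uniqueness of reduced binary forms.

**Step 4: matching from $Q$ to $Q'$, assuming $a_3\asymp T^2$.** There are three cases.

*(a) $T$ is bounded.* A fixed vector has a bounded value, which $Q'$ takes at a bounded vector. So it has a fixed match.

*(b) $T\to\infty$ and $U\le T^{1/4}$.* Fix $k$, and let $t=O(U)$. The values $Q(s,t,k)$ with $|s+\beta(t,k)|\le T$ lie in $O(U)=o(T^{1/3})$ rows of $Q'$. By Lemma 3, $(t,k)$ corresponds to some $(t',k')$ with $t'=O(U)$ and $k'=O(1)$, uniformly in $t$. If $U$ is bounded, we are done.

If $U\to\infty$, then also $a_2\to\infty$, so Step 3 gives $b=b'$. Apply Lemma 3 to $\overline Q/b$ and $\overline Q{}'/b$. The $k'$ with $h'k'^2\ne hk^2$ account for only $O(U^{2/3})$ of the integers $|t|\le U$. For every other such $t$ there are a bounded $k'$ with $h'k'^2=hk^2$ and signs $\epsilon,\epsilon'$ such that

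$$t'=\epsilon(t+\gamma k)-\gamma'k'\in\mathbb Z,\qquad \beta'(t',k')\equiv\epsilon'\beta(t,k)\pmod1.$$

For given $k',\epsilon,\epsilon'$, the integers $t$ satisfying these conditions form a coset of a subgroup, or the empty set. By Lemma 2 these sets cover $\mathbb Z$. For fixed $t$ the resulting $t'$ is bounded. So every fixed vector has a fixed match.

*(c) $T\to\infty$ and $U>T^{1/4}$.* Call the line $(s,t)+kv=0$ the **axis**. We claim:

$$\text{every fixed }x\text{ off the axis has a fixed match }y\text{ with }h'y_3^2=hx_3^2. \tag{4}$$

Fix $k=x_3$. The values of size $O(T^2)$ on this layer of $Q$ lie in boundedly many layers $y_3=k'$ of $Q'$, with $h'k'^2=O(T^2)$. If $B=B'$, Proposition D applies directly.

In the other case of Step 3, the substitution $(s,t)\mapsto(s-t,2t)$ turns $s^2+st+t^2$ into $s^2+3t^2$. Split each layer having the first quadratic part into two cosets, and then apply Proposition D.

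In both cases we obtain $y$ with $Q'(y)=Q(x)$ and $h'y_3^2=hk^2$. If $a_2$ is bounded, then $y$ is bounded.

If $a_2\to\infty$, keep $z=(x_2,x_3)$ and let $x_1$ run over the fixed integers, omitting at most one point on the axis. Then $b(y_2+\gamma'y_3)^2\le Q(x)-hk^2=O(b)$, with a constant independent of $x_1$. So the resulting pairs $(y_2,y_3)$ lie in a fixed finite set. By Lemma 3, one of them corresponds to $z$. This proves (4).

**Step 5: $a_3\asymp a_3'$.** We may suppose $a_3\le a_3'$, so that Step 4 applies. If $a_3'/a_3\to\infty$, all the matches found there have $y_3=0$.

Choose a rational positive definite pair in the space $W$ of Lemma 1. We obtain a rational positive ternary form whose values off one line are all values of a rational positive binary form. Take a large prime $p$ at which the binary form is anisotropic. Its nonzero values have even valuation at $p$. But the ternary form has a nonsingular zero modulo $p$, so it has valuation one on an entire residue class modulo $p^2$. This is a contradiction.

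Therefore Step 4 applies in both directions.

**Step 6: the axis in case (c).** Taking $x_3=1$ in (4), in both directions, shows that $h/h'$ and $h'/h$ are integers. So $h=h'$, and in (4) we may take $y_3=x_3$.

Let $x\ne0$ be a fixed vector on the axis, and put $k=x_3$. Its layer has values $hk^2+V(B)$. If $kv'\in\mathbb Z^2$, then $x$ has the fixed match $(-kv',k)$.

Suppose instead that $kv'\notin\mathbb Z^2$. By (4) in both directions, the values of $B'$ at bounded points of $\mathbb Z^2+kv'$ include $1$ and $4$, and they all lie in $V(B)\setminus\{0\}=V(B')\setminus\{0\}$. In particular they are all at least $1$.

Take $u$ in this coset with $B'(u)=1$, and put $e_1=(1,0)$. Since $B'(u+e_1)+B'(u-e_1)=4$, the set $V(B')$ meets $[2,3]$. Hence $b'\le a_2'\le3$.

Rounding the two coordinates in turn gives a bounded point of the coset with value at most $(1+b')/4\le1$. Equality must hold throughout. This forces $B'=s^2+3t^2$ and $kv'\equiv(\tfrac12,\tfrac12)\pmod{\mathbb Z^2}$. All values on that coset are odd, so $4$ does not occur, a contradiction.

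This proves Proposition B and completes the proof of the Theorem. ∎
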